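# A finite-temperature chiral glass phase of the uniformly frustrated XY model on a periodic planar lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that frustration without disorder can produce an equilibrium glass phase in two dimensions. The system is the XY model with identical nearest neighbor couplings in a uniform transverse magnetic field, on a specially constructed periodic planar lattice. On an open interval of temperatures, the Edwards–Anderson order parameter of the supercurrents is close to one, the glass susceptibility is proportional to the volume, and there is no Bragg peak at any wave vector. There are uncountably many pure states. The spins themselves do not freeze. The proof is an exact renormalization through a hierarchy of tile models.

## I. Introduction

Reid, Bose and Mitrović [1] simulated the frustrated XY model on the Penrose, octagonal, honeycomb and bathroom tile lattices. They concluded that a two-dimensional array in a uniform field can enter a glass phase at nonzero temperature, with neither disorder nor quasiperiodicity. Halsey [2] had made a similar proposal for the square lattice at irrational flux.

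The conclusion has remained in doubt. The order parameter measured in [1], the Edwards–Anderson parameter of the spins, vanishes in equilibrium by a known argument of Mermin–Wagner type [3]. Later simulations of the honeycomb and square lattices pointed to slow dynamics or to vortex crystals [4,5]. One possibility is left open: the gauge-invariant currents, or chiralities, may freeze while the spins do not [6].

In this work we show that this happens on a periodic lattice. The Hamiltonian is that of [1], but the lattice is designed for the purpose and has a very large unit cell. To our knowledge this is the first proof of a glass phase in the uniformly frustrated XY model in two dimensions.

Section II states the theorem and constructs the lattice. Section III carries out the renormalization and evaluates the order parameter, structure factor and glass susceptibility. Section IV compares the result with earlier work, and Sec. V contains our conclusions.

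## II. The Model

The Hamiltonian is

$$H=-J\sum_{[ij]}\cos(\theta_i-\theta_j+A_{ij}),\qquad A_{ij}=\frac{2\pi}{\Phi_0}\int_{\mathbf r_i}^{\mathbf r_j}\mathbf A\cdot d\mathbf l, \tag{1}$$

where $\mathbf A$ describes a uniform field $B$. Bonds are straight and do not cross. Unit cells are labeled by $x\in\mathbb Z^2$. We mark one bond in the unit cell and write $\kappa_x=\sin(\theta_i-\theta_j+A_{ij})$ for its current in cell $x$. Let $\Delta_R=[-R,R]^2\cap\mathbb Z^2$ and $N=|\Delta_R|$.

**Theorem.** *Let $J>0$, $B\ne0$ and $T_0>0$. There is a connected periodic planar lattice, with every plaquette either unfrustrated or fully frustrated, and an open interval of temperatures containing $T_0$, such that at each temperature in the interval the model (1) has a Gibbs state with the following properties.*

*(a) The currents are frozen:*
$$q_{EA}=\liminf_{R\to\infty}\frac1N\sum_{x\in\Delta_R}\langle\kappa_x\rangle^2\ge0.9 .$$

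*(b) They have no Bragg peak:*
$$\lim_{R\to\infty}\ \sup_k\ \frac1{N^2}\Big\langle\Big|\sum_{x\in\Delta_R}e^{ik\cdot x}\kappa_x\Big|^2\Big\rangle=0 .$$

*(c) For large $R$, the glass susceptibility $\chi_G=N^{-1}\sum_{x,y\in\Delta_R}\langle\kappa_x\kappa_y\rangle^2$ is at least $0.8N$.*

*At these temperatures the model has uncountably many pure Gibbs states.*

By a chiral glass we mean a phase with these properties. We first construct a discrete model and then realize it, up to a small error, by (1). The main difficulty is to keep this error from growing with the length scale.

### A. Tile sets

Regard the sites of $\mathbb Z^2$ as unit squares. Each edge carries a *letter*, made of a color from a finite set and a sign $\pm1$. The *flip* reverses all signs. A *tile set* is a flip-invariant function $w\in\{0,1\}$ of the four letters around a site. The site is *valid* if $w=1$. We write $\sigma(x)$ for the sign on the left edge of $x$.

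A tile set $w$ *simulates* $w'$ with zoom $Q$ if the following conditions hold.

1. Colors include position labels in $(\mathbb Z/Q)^2$, which validity forces to advance by unit steps. A *block* is a $Q\times Q$ square with labels running from $(0,0)$ to $(Q-1,Q-1)$.
2. Each letter of $w'$ is represented by the same number of *codewords*, which are words along a block side. Different letters have disjoint sets of codewords, and the encoding commutes with the flip.
3. A block has no valid filling unless its four sides are codewords. If they are, the number of valid fillings is a positive constant times the value of $w'$ on the decoded letters.

We construct tile sets $w_\ell$, for all large $\ell$, such that $w_\ell$ simulates $w_{\ell+1}$ with zoom $Q_\ell=2^\ell$. Fix

$$t=4\times10^7,\qquad n=10t^2+1 .$$

**Odd levels.** Here we use the construction of Durand, Romashchenko and Shen [7, Sec. 2.2]. A codeword displays the bits of the simulated color, and all its signs equal the simulated sign. Every interior edge of the block carries three more bits, constant over the block, which give the signs of the other three sides relative to the left side.

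Wires bring these data to the space-time diagram of a universal Turing machine. The machine runs a prescribed program checking $w_{\ell+1}$, and it must accept.

Interior horizontal edges have the sign $\sigma'$ of the left side. The site with label $(p,q)$ has

$$\sigma(x)=(-1)^{pq}\sigma' . \tag{2}$$

These are flip-invariant local rules, and the filling is unique. Colors have $2\ell+O(1)$ bits.

**Even levels.** These levels hide the simulated letters from small perturbations. We use the theorem of Ben-Or, Goldwasser and Wigderson [8], which says the following.

Let a Boolean circuit compute a bit $f$ from $P$ inputs. There is a protocol in which $P$ parties, each holding one input and a random bit string, exchange pairwise messages and all output $f$. For fixed $P$ its complexity is polynomial in the circuit size. Suppose that a fixed set of fewer than $P/3$ parties deviates arbitrarily. The joint law of what they see and what the others output can be reproduced exactly in an ideal experiment. In that experiment they choose substitute inputs without knowing the other inputs, and everyone is then told the value of $f$.

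In particular, let the deviating parties send prescribed messages. The probability that they also receive prescribed messages, and that all honest parties output 1, has the form

$$\sum_v\varphi(v)f(u,v). \tag{3}$$

Here $u$ denotes the honest inputs, $v$ runs over substitute inputs, and $\varphi$ does not depend on $u$.

We arrange a block as follows. The constant $W$ below depends only on $n$.

*Shares.* Each side carries, on $n^2$ designated edges, an $n\times n$ matrix of bit strings called shares.

*Patches.* Each side $e$ is straddled by a rectangle of sites, its patch, which crosses $e$ along an odd number of edges. The part of a patch in either block has both dimensions at least $n$. At a site of a patch, the four signs must agree. The patch of the left side covers every site farther than $W$ from the sides of the block. A gap of exactly $2n$ sites separates it from each of the other three patches, and all other gaps between patches are wider.

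*Readers.* Each of the three gaps is crossed by $n$ widely spaced straight rows of $2n$ sites, called readers. The bit of a reader records whether its two signs along the row differ. The sum modulo 2 along a row is therefore the relative sign of the two patches. Signs are otherwise unconstrained.

*Parties.* Each share and each reader bit is the input of one party, so $P=10n^2$. The inputs form seven matrices. Let $f=1$ if, within each matrix, all rows have the same sum modulo 2, and the seven sums describe a valid tile of $w_{\ell+1}$.

*Wires.* Each party is represented by a connected wire starting at its input. The wire carries the party's *view*: its input, random string and received messages. The view must be constant along the wire, contain the correct input, and give output 1. Every two wires meet at a designated site, where the messages between the two parties are checked for consistency. This use of views comes from [9]. We draw the wires with boundedly many straight segments, within distance $W$ of the block sides, and with at most two wires through any site. Unused color fields must be blank.

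A codeword for color $c$ and sign $\sigma'$ has all row sums of its share matrix equal to $c$, and has sign $\sigma'$ where the patch crosses the side. Pairwise consistent views are exactly the views of an execution of the protocol, one execution for each choice of random strings. Conditions 1–3 follow. Farther than $W$ from the sides of a valid block, colors contain only position labels and

$$\sigma(x)=\sigma' . \tag{4}$$

**Closing the definition.** As in [7, Sec. 2.3], a single program with access to its own text checks $w_\ell$ for all even $\ell$. It first builds a circuit of size polynomial in $\ell$ for the local rules of $w_{\ell+1}$. These rules contain the text of the program, but checking them does not require running it. The program then checks the protocol rules above.

Views have length polynomial in $\ell$. We pad the even-level colors to $2^{\lfloor\sqrt\ell\rfloor}$ bits, so that their length is known in advance. The running time is $2^{O(\sqrt\ell)}=o(Q_{\ell-1})$. Everything therefore fits for $\ell\ge\ell_0$, where $\ell_0$ is a large even number. We increase $\ell_0$ below when necessary.

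### B. The lattice

Let $\Lambda$ be a square of sites. A *polymer* is a nearest neighbor connected subset of $\Lambda$. Two polymers are *compatible* if they neither overlap nor share an edge. A polymer is *interior* if it avoids the outermost layer of $\Lambda$.

A *perturbed tile model* assigns to letters $s$ and a compatible family $\mathcal C$ the weight

$$g(s)\prod_{C\in\mathcal C}z(C,s)\prod_{x\text{ not covered by }\mathcal C}w(s\text{ at }x). \tag{5}$$

The factor $g\ge0$ depends only on the boundary letters. The activity $z(C,s)\ge0$ depends only on the edges of the sites of $C$. It is flip invariant, and translation invariant among interior polymers.

We first use couplings $\pm J$ and no field. A *link* is a two-terminal network made by series and parallel composition of chains, each having at least two bonds. Integrating out its internal spins gives a weight $e^{V(\theta)}$, where $\theta$ is the phase difference between the terminals.

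**Lemma 1.** *At temperature $T_0$, every even continuous function on the circle is a uniform limit of link potentials $V$, up to additive constants.*

*Proof.* The set $\mathcal V$ of such limits is closed under addition, series composition and $\theta\mapsto\theta+\pi$. A chain of $m$ positive bonds has weight proportional to $1+2\sum_{k\ge1}r_k^m\cos k\theta$, where $r_k=I_k(J/T_0)/I_0(J/T_0)$ decreases strictly with $k$. Its potential is $2r_1^m(\cos\theta+o(1))$. Taking parallel copies shows that $K\cos\theta\in\mathcal V$ for every real $K$.

Suppose that all real multiples of the harmonics below $k$ belong to $\mathcal V$. Two potentials $K\cos\theta$ in series give $\ln I_0(2K\cos(\theta/2))$. The product formula for $I_0$ gives

$$\ln I_0(y)=\sum_{m\ge1}(-1)^{m+1}c_my^{2m},\qquad c_m>0 .$$

After the lower harmonics are canceled, the potential is $(-1)^{k+1}2c_kK^{2k}\cos k\theta+O(K^{2k+2})$. Parallel copies with $K\to0$ give every positive multiple of $(-1)^{k+1}\cos k\theta$.

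For odd $k$, a shift by $\pi$ gives the other sign. For even $k$, two copies of $-\gamma\cos k\theta$ in series give $\frac12\gamma^2\cos k\theta+O(\gamma^4)$, and we again take parallel copies. Thus $\mathcal V$ contains all even trigonometric polynomials. ∎

**Lemma 2.** *For any tile set $w$ and any $\delta>0$, there is a lattice of the kind described in the Theorem on which (1), for $T$ near $T_0$, has the representation (5) with $z(C,s)\le\delta^{|C|}$. Every choice of $g$ giving positive total weight corresponds to a mixture of spin boundary conditions. At uncovered sites, $\sigma(x)\kappa_x\ge0.99$.*

*Proof.* For large $M$, assign to the colors distinct angles $\alpha(c)\in(2\pi/M)\mathbb Z$ with $\sin\alpha(c)>0.995$. The letter $(c,\sigma)$ has angle $\sigma\alpha(c)$.

On each edge $e$, place a *rung* of two spins $a_e,b_e$, whose angle is $\theta_{b_e}-\theta_{a_e}$. Inside each site, place a wheel with one hub and eight rim spins, two spins $p_e,q_e$ facing each rung. Join $p_e$ to $a_e$ and $q_e$ to $b_e$. This skeleton is planar. We first give its connections ideal weights.

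Let $D$ be the set of angles that are multiples of $\pi/M$. Consider all assignments $\xi\in D^8$ to the rim for which the four differences $\xi(q_e)-\xi(p_e)$ represent a valid tile. Choose distinct offsets $\epsilon_\xi$ with $|\epsilon_\xi|<\pi/4M$ and $\epsilon_{-\xi}=-\epsilon_\xi$. Use the following even weights.

- The spoke to rim spin $v$ has weight $\sum_\xi\delta(\theta_v-\theta_{\rm hub}-\epsilon_\xi-\xi(v))$.
- A rim connection has a continuous nonnegative weight equal to 1 on $D$ and to 0 on $D+\epsilon_\xi-\epsilon_{\xi'}$ for $\xi\ne\xi'$.
- A connection to a rung has weight $u(\theta)=\cos(M\theta/2)$ for $|\theta|\le\pi/M$, and 0 otherwise.

The rim forces all spokes to select the same $\xi$, and the integration over the hub removes $\epsilon_\xi$. We also have

$$u(\theta)u(\theta+2\pi k/M)=0\quad(k\not\equiv0\bmod M),\qquad\sum_{d\in D}u(\theta+d)^2=1 .$$

Integrating out a wheel therefore gives a continuous function $Z$ of the eight adjacent rung spins. When the four rung angles are letter angles, $Z=w$, whatever the overall phases of the rungs.

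By Lemma 1 we can replace the ideal connections by links. We approximate the continuous weights uniformly and the spoke measures weakly, up to constant factors. This changes $Z$ uniformly by at most a prescribed $\gamma$. Choose small disjoint arcs around the letter angles, symmetrically under $\theta\mapsto-\theta$, on which $|Z-w|\le2\gamma$ and $\sigma\sin\theta\ge0.99$.

Join $a_e$ and $b_e$ by one positive bond in parallel with a link. On the left rung of each site this is the marked bond. By Lemma 1, the weight of the rung angle can be normalized to have mass within $\gamma$ of 1 on each arc, and mass at most $\gamma'$ off the arcs. Make the arc masses exactly 1 by moving their square roots into the adjacent factors $Z$. After multiplying $Z$ by a constant $1+O(\gamma)$, we have

$$Z=w+h,\qquad0\le h\le c\gamma,$$

when all four angles lie in arcs. Otherwise put $w=0$ and $h=Z\le c$. In this proof $c$ is independent of $\gamma$ and $\gamma'$. Assign letters to the angles off the arcs in any flip-covariant way.

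Expanding $\prod_x(w+h)$ gives (5). The activity $z(C,s)$ is the integral of $\prod_{x\in C}h$ over rung spins with the given letters, the angles on the boundary of $C$ being restricted to their arcs. Summing over the set of rungs that are off the arcs gives

$$z(C,s)\le(c\gamma)^{|C|}(1+\gamma'/\gamma^2)^{4|C|}.$$

This is at most $\delta^{|C|}$ if $\gamma$ and then $\gamma'$ are small. The estimates persist near $T_0$ by continuity. The flip is the exact symmetry $\theta\mapsto-\theta$, and $g$ only weights the boundary rungs.

It remains to produce the negative bonds by the field. Draw each link with straight bonds inside a thin triangle based on its skeleton edge, using Fáry's theorem, and move the vertices slightly to rational points. Dilate by a large factor chosen so that every plaquette has integer flux in the field $B$. In each chain whose product of signs is negative, displace one internal vertex so that it sweeps half a flux quantum. For a large dilation these displacements are tiny and create no crossings. The plaquette fluxes now equal those of the $\pm J$ network modulo 1, so the two models are gauge equivalent. ∎

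Put

$$\eta_\ell=\exp(-8^\ell),\qquad\delta_\ell=\eta_\ell^{802}.$$

The lattice of the Theorem is the one given by Lemma 2 for $w_{\ell_0}$ and $\delta_{\ell_0}$.

## III. Results of the renormalization analysis

Fix a large even $L$. Let $\Lambda_L$ be a single site, and obtain $\Lambda_\ell$ by replacing every site of $\Lambda_{\ell+1}$ by a block. Let $g_L$ prescribe one valid tile with $\sigma=+1$. Let $g_\ell$ vanish unless all boundary block sides are codewords, in which case it equals $g_{\ell+1}$ of the decoded letters. From now on $c$ denotes constants independent of the level and of $L$.

### A. Contours

Consider (5) at level $\ell$, and write $Q=Q_\ell$. A *perfect block* is a block consisting of uncovered sites. Its *frame* is the position of its corner modulo $Q$, taken in $[0,Q)^2$. Distinct perfect blocks are disjoint.

Sites of $\Lambda_\ell$ in no perfect block are *debris*. A perfect block is *good* if it does not touch debris, even at a corner. We fill the outside of $\Lambda_\ell$ with blocks of frame 0 and declare them good. A *contour* is a nearest neighbor component $\Gamma$ of the complement of the good blocks, together with its letters and polymers. Its weight is the product of its polymer activities.

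A good block in $\Lambda_\ell$ is surrounded by eight perfect or outside blocks of its own frame. Hence good blocks with different frames are at distance at least $Q$ in the maximum norm.

The complement of $\Gamma$, with corner contact counted as connection, consists of an exterior and some holes. Each of these has a connected boundary lined with good blocks. Each is therefore a union of squares of a single frame.

An outermost contour has exterior frame 0. If one of its holes has frame $b$, translate that hole and all its contents by $-b$. Components with equal frames move together. Components with different frames move relative to each other by less than $Q$. The holes therefore still touch neither one another nor the exterior.

The remaining squares of frame 0 form a connected set $S\subset\Lambda_{\ell+1}$, the *support* of the contour, with $Q^2|S|=|\Gamma|$. Repeat this operation inside the holes. Only interior polymers are moved, and they remain interior, so no activity changes. We call a connected set together with its holes its *hull*.

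**Lemma 3.** *This operation turns (5), up to a constant factor, into a perturbed tile model for $w_{\ell+1}$ whose polymers are the supports. At most $\eta_\ell^{-|S|}$ contours have support $S$. If such a contour contains the polymers $C_i$, then*

$$|S|\le200\sum_i(1+|C_i|/Q). \tag{6}$$

*Proof.* The supports obtained are compatible. Conversely, take compatible supports, a contour for each, and valid fillings of the other blocks with matching codewords. Undoing the translations reconstructs a unique configuration.

We sum over the fillings of the good blocks and over the codewords on sides that belong to no support. By conditions 2 and 3, this gives $w_{\ell+1}$ on each good block, times a constant per block and a constant per side. We extract these constants for the whole of $\Lambda_{\ell+1}$, which divides the weight of each support by a number at least 1.

Letters on the boundary of a support are obtained by decoding. Letters on its inner sides are chosen uniformly at random, except for the small contours of Sec. III B, where they too are decoded. The resulting activities have the required locality and symmetries.

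A contour with support $S$ is a connected set of $Q^2|S|$ sites containing a prescribed site next to its exterior. Colors have $o(Q)$ bits. The number of choices of sites, letters and polymers is thus at most $\exp(Q^3|S|)=\eta_\ell^{-|S|}$.

An uncovered debris site determines a $Q\times Q$ square through its label. That square contains a covered site, which is reached from it through debris. So every site of $\Gamma$ lies within $2Q$ of one of its polymers. Every block of $S$ meets $\Gamma$, since a block contained in a hole $H$ of frame $b$ is also contained in $H-b$. A polymer $C$ meets at most $8(1+|C|/Q)$ blocks. Taking $5\times5$ neighborhoods of these blocks gives (6). ∎

### B. Small contours

At an even level, call a contour *small* if its polymers cover at most $t$ sites. All other contours, at either parity, are *large*.

In a small contour, start with the covered sites and repeatedly replace two touching rectangles by their bounding rectangle. We obtain a union $F$ of nontouching rectangles whose total width and total height are each at most $t$. Thus $|F|\le t^2$, and the complement of $F$ is connected.

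Position labels propagate through this complement, so all holes have the exterior frame. The contour consequently coincides with its support. It consists of the blocks meeting its polymers and the blocks of $\Lambda_\ell$ touching those. On each inner side we decode the color as the most frequent row sum, and the sign as the majority sign across the patch.

**Lemma 4.** *The total activity of the small contours with support $S$ and decoded letters $s'$ has the form*

$$z_0(S)\prod_{X\in S}w_{\ell+1}(s'\text{ at }X), \tag{7}$$

*where $z_0(S)$ does not depend on $s'$.*

*Proof.* Fix the polymers. Call a party *corrupted* if its wire meets $F$, or if the wire holding the same share in the adjacent block meets $F$. There are at most $4t^2<P/3$ corrupted parties.

Fix the colors on the edges of $F$, the views along corrupted wires, and the corrupted shares. We still have to sum over signs, honest shares and honest views.

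Every consistency check involving an honest party lies outside $F$ and is enforced. The fixed views thus prescribe all messages between corrupted and honest parties. In each block, the sum over honest views is a constant times (3), with $\varphi$ determined by the fixed data.

Write $f=f_0f_1$, where $f_0$ tests agreement of the row sums and $f_1$ tests validity of the tile they describe. Call a row *clean* if it has no corrupted party and, in the case of a reader row, the patch sites at its ends lie outside $F$. At most $5t^2<n/2$ rows of any matrix are not clean.

The part of a patch in $S\setminus F$ is connected. Its sign is therefore constant and agrees with the majority decoding. When $f_0=1$, the clean rows show that $f_1$ equals $w_{\ell+1}$ evaluated on $s'$. This produces the product in (7).

We show that the remaining sum, containing only the factors $f_0$, is independent of $s'$.

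To change the color of a side by a bit string $d$, add $d$ to one fixed honest share in each row of its matrix. This preserves $f_0$ in the adjacent blocks, for every choice of substitute inputs. It changes no polymer activity.

To change the sign of a side, consider the $n$ rings of sites at distances $1,\dots,n$ from its patch. One of them contains neither a site of $F$ nor a corrupted reader. Reverse the signs on all edges of the sites strictly inside that ring. Each polymer lies wholly inside or outside, so its activity is unchanged. In each reader row ending on the patch, exactly one honest bit changes. Hence $f_0$ is unchanged as well.

Both maps are weight-preserving bijections, and both send boundary codewords to codewords. Together they connect all values of $s'$. ∎

### C. Flow of the activities

**Lemma 5.** *If $\ell$ is even and the level-$\ell$ activities are at most $\delta_\ell^{|C|}$, then two exact resummations with nonnegative terms give a perturbed tile model at level $\ell+2$ with activities at most $\delta_{\ell+2}^{|C|}$.*

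*Proof.* Write $\eta=\eta_\ell$. A contour with $m$ covered sites has weight at most $\eta^{802m}$, and (6) gives $|S|\le400m$. For a large contour we also have $m>t$, so $m\ge(|S|+t)/401$. By Lemma 3, the activities of small and large contours satisfy

$$z_0(S)\le\eta^{|S|},\qquad z_1(S,s')\le\eta^{|S|+t}. \tag{8}$$

Fix the family $\mathcal L$ of large supports. By (7), every site outside them carries the factor $w_{\ell+1}$. The small supports form a gas with activities $z_0$, independent of the letters, and constrained to be compatible with $\mathcal L$.

The cluster expansion [10] of its partition function is

$$\ln\Xi(\mathcal L)=\sum_{U\text{ compatible with }\mathcal L}\phi(U),\qquad|\phi(U)|\le A(U):=(c\eta)^{|U|}.$$

Here $U$ runs over finite connected subsets of $\mathbb Z^2$, and $\phi(U)=0$ unless $U\subset\Lambda_{\ell+1}$.

Let $m(U)\le5|U|$ count the members of $\mathcal L$ incompatible with $U$, and put

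$$\psi(U)=m(U)A(U)-\phi(U)\,1_{m(U)>0}\ \ge0 .$$

Then

$$\frac{\Xi(\mathcal L)}{\Xi(\emptyset)}=\prod_{S\in\mathcal L}\exp\Big(-\sum_{U\text{ incompatible with }S}A(U)\Big)\prod_U\big[1+(e^{\psi(U)}-1)\big].$$

Expand the last product, and project each selected $U$ onto $\Lambda_{\ell+1}$ by the nearest point map. The new polymers are the components of the union of the large supports and these projections.

The weight factorizes over the components and is nonnegative. A set $U$ that leaves $\Lambda_{\ell+1}$ contributes only to polymers that are not interior. Translation invariance is therefore preserved for interior polymers.

Each new polymer $C$ contains a large support, and $e^{\psi(U)}-1\le(c\eta)^{|U|}$. The sizes of the pieces forming $C$ add up to at least $|C|$. After we extract $\eta^{t+|C|/2}$, a piece of size $r$ has weight at most $(c\sqrt\eta)^r$. The sum over all families of pieces touching $C$ is then at most $e^{|C|}$. Thus the level-$(\ell+1)$ activities obey

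$$z(C,s')\le\eta^{t+|C|/2}e^{|C|}\le\eta^{(|C|+t)/3}. \tag{9}$$

Apply Lemma 3 again. Since $Q_{\ell+1}\ge t$, Eqs. (6) and (9) bound the weight of a contour by $\eta^{t|S|/600}$. There are at most $\eta^{-8|S|}$ contours with support $S$. Finally $\delta_{\ell+2}=\eta^{64\cdot802}$ and $t/600-8>64\cdot802$. ∎

All terms in these resummations are nonnegative. We can therefore sample the configurations $\omega_L,\omega_{L-1},\dots,\omega_{\ell_0}$ of letters and polymers from the top down. Given $\omega_{\ell+1}$, the steps are as follows.

1. Resolve each polymer independently into its large contours.
2. If $\ell$ is even, draw the small supports from their gas, and then draw their contours.
3. Draw the remaining codewords and block fillings uniformly.
4. Translate the holes back.

At the bottom level we draw the rung spins as in Lemma 2. Apart from the gas in step 2, each choice depends only on the polymer, support, side or block concerned. All steps commute with the flip and, away from the boundary, with translations.

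### D. Edwards–Anderson order parameter

We first recall why the spins cannot freeze [3]. Condition on the spins farther than $R$ from site 0, and shift $\theta_j$ to $\theta_j+ia_j$, where

$$a_j=\gamma\max\{0,\ln[R/(1+|\mathbf r_j-\mathbf r_0|)]\}.$$

For any $A_{ij}$ this gives

$$|\langle e^{i\theta_0}\rangle|\le\exp\Big(-a_0+\frac JT\sum_{[ij]}[\cosh(a_i-a_j)-1]\Big)\le R^{-\gamma+O(\gamma^2J/T)}.$$

For small $\gamma$ the bound tends to zero. This applies to our lattice and to all four lattices of [1].

We turn to the currents. For a cell $x$, let $x_\ell$ be the site of $\Lambda_\ell$ lying above it, and let $(p_\ell,q_\ell)$ be the position of $x_\ell$ in its block of frame 0. Put the origin at the cell whose positions are $(Q_\ell/2,Q_\ell/2)$ at every level. By Lemma 2, any subsequential limit as $L\to\infty$ is a Gibbs state of (1). This is the state in the Theorem. The estimates below are uniform in $L$.

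For even $j\ge\ell_0$, let $G_j$ consist of the cells for which $x_\ell$ is farther than $W+10\ell$ from the sides of its block at every even level $\ell\ge j$. Our choice of origin gives, for all $R$,

$$\frac{|\Delta_R\setminus G_j|}{N}\le d_j:=c\sum_{\ell\ge j}(W+\ell)2^{-\ell}. \tag{10}$$

Define

$$\rho_j(x)=\prod_{\ell>j,\ \ell\text{ odd}}(-1)^{p_\ell q_\ell}. \tag{11}$$

For fixed $x$, all sufficiently high factors equal 1.

Call $x$ *undisturbed down to level $j$* if the top site is uncovered and, for every $j\le\ell<L$, the site $x_{\ell+1}$ lies in the hull of no support of a level-$\ell$ contour. The block represented by $x_{\ell+1}$ is then good, is not translated, and meets the hull of no level-$\ell$ polymer.

Large supports lie inside polymers of the level above. Below the top, the first disturbance must therefore come from a small support. The conditional probability of a given small support is at most $z_0(S)$. By (8),

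$$\Pr(x\text{ is undisturbed down to level }j)\ge1-c\eta_j. \tag{12}$$

On this event, if $x\in G_j$, Eqs. (2) and (4) give $\sigma(x_j)=\rho_j(x)$.

Take $j=\ell_0$, with $\ell_0$ large. Lemma 2 gives $\rho_{\ell_0}(x)\langle\kappa_x\rangle\ge0.98$ on $G_{\ell_0}$, which has density at least $0.99$. This proves (a).

### E. Structure factor

To exclude even weak Bragg peaks, we must control the thermal corrections to the pattern (11).

**Lemma 6.** *There are numbers $\epsilon_j\to0$ and functions $a_j$, with $|a_j|\le1$ and $a_j(x)$ depending only on the positions of $x$ at levels up to $j$, such that*

$$|\langle\kappa_x\kappa_y\rangle-a_j(x)\rho_j(x)\,a_j(y)\rho_j(y)|\le\epsilon_j \tag{13}$$

*whenever $x,y\in G_j$ and $|x_j-y_j|_\infty>30j$.*

*Proof.* Measure lengths in level-$j$ sites, and take the squares of radius $10j$ around $x_j$ and $y_j$. By (12), with probability at least $1-c\eta_j$ no polymer hull of $\omega_j$ meets these squares. Their colors then consist only of position labels, and their signs equal $\rho_j(x)$ and $\rho_j(y)$.

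Define a reference experiment on one such square alone. Start with these labels and positive signs, and perform the downward sampling with the translation-invariant activities of interior polymers. Let $a_j(x)$ be the resulting mean of $\kappa_x$. We couple the true system to two independent reference experiments, flipped by $\rho_j(x)$ and $\rho_j(y)$.

Every contour encountered in the squares is small or descends from a small contour at a level at most $j-2$. Its hull has diameter at most $400t/Q_{j-1}<1$.

Suppose that the level-$(\ell+1)$ configurations agree within radius $r$ of the two centers. Use the same local random choices in both systems. The gases of small supports then have the same activities and exclusions within radius $r-2$.

Let $D=Q_{\ell+1}\cdots Q_{j-1}$ be the number of level-$(\ell+1)$ sites per unit length. Whenever a gas is drawn, $D\ge2^{j-1}$. The gas is exponentially mixing by (8) and [10]. The two gases can thus be coupled to agree within radius $r-3$, with failure probability at most $c(jD)^2e^{-D}$. The level-$\ell$ configurations then agree within radius $r-5$.

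There are at most $j$ steps, so the centers remain in the region of agreement. The total failure probability tends to zero with $j$. ∎

Let $\Delta$ be the square of cells below one site of level $j'>j$. The average of $a_j(x)\rho_j(x)e^{ik\cdot x}$ over $\Delta$ factorizes into one factor for the levels up to $j$ and one for each higher level. Every factor has modulus at most 1. Each odd level between $j$ and $j'$ contributes at most

$$\max_{|\alpha|=|\beta|=1}\frac{|1+\alpha+\beta-\alpha\beta|}{4}\le\max_{|\alpha|=1}\frac{|1+\alpha|+|1-\alpha|}{4}=\frac1{\sqrt2}.$$

The fraction of pairs in $\Delta$ that are too close for (13) tends to zero as $j'\to\infty$. Hence, uniformly in $k$,

$$\frac1{|\Delta|^2}\Big\langle\Big|\sum_{x\in\Delta}e^{ik\cdot x}\kappa_x\Big|^2\Big\rangle\le\epsilon_j+4\,\frac{|\Delta\setminus G_j|}{|\Delta|}+o(1)\qquad(j'\to\infty). \tag{14}$$

Up to a negligible boundary layer, $\Delta_R$ is a union of such squares. Use convexity and (10), and let $R$, $j'$ and $j$ tend to infinity in that order. This proves (b).

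### F. Glass susceptibility and pure states

The matrix $\langle\kappa_x\kappa_y\rangle$ dominates $\langle\kappa_x\rangle\langle\kappa_y\rangle$ as a quadratic form. Its largest eigenvalue is therefore at least $\sum_x\langle\kappa_x\rangle^2$, and

$$\chi_G\ge\frac1N\Big(\sum_x\langle\kappa_x\rangle^2\Big)^2 .$$

Thus (a) implies (c). Statements (b) and (c) also hold in the equal mixture of our state with its time reverse, where every mean current is zero.

To count pure states, average our state over translations by vectors in $\Delta_R$, and take a subsequential limit $\bar\mu$. This is a translation-invariant Gibbs state. Averaging (14) and using (10) shows that it also satisfies (b).

For odd $\ell$, let $v_\ell$ be the horizontal translation by two level-$\ell$ sites. It preserves $\rho_{\ell_0}$ except on a set of density at most $2/Q_\ell$. By (10) and (12),

$$\langle\kappa_0\kappa_{v_\ell}\rangle_{\bar\mu}\ge\tfrac12\qquad\text{for every odd }\ell>\ell_0. \tag{15}$$

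Suppose that there were only countably many pure states. The decomposition of $\bar\mu$ into pure states is unique [11], so its weights are translation invariant. Every state of positive weight then has a finite orbit under translations and is periodic.

By (b) and Jensen's inequality, all Fourier coefficients of the mean current vanish in each of these states. Their mean currents are therefore zero. Pure states cluster [11], so $\langle\kappa_0\kappa_v\rangle\to0$ as $|v|\to\infty$ in each of them. By dominated convergence the same holds in $\bar\mu$, contradicting (15). This completes the proof of the Theorem. ∎

## IV. Comparison with results on other lattices

For the honeycomb lattice, Granato [4] found dynamical freezing near the temperature reported in [1], but no equilibrium transition there. Korshunov and Douçot [12] predicted that anharmonic fluctuations select a periodic vortex pattern in very large samples. For the square lattice near irrational flux, simulations have supported either ordered vortex states [5] or a zero-temperature transition [4]. Our theorem shows that the absence of a glass on those lattices cannot follow from dimension, periodicity and the form of (1) alone.

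Equilibrium order without Bragg peaks was proposed by Ruelle [13], and was discussed as a description of glasses by Kurchan and Levine [14]. The closest rigorous constructions known to us use discrete variables with designed interactions.

- Van Enter, Miękisz and Zahradník [15] obtained Thue–Morse order in three dimensions, using rapidly decaying interactions of infinite range.
- Miękisz and Taati [16] obtained quasicrystalline Gibbs states with finite-range interactions in four dimensions.
- The histories of Gács's cellular automaton [17] define two-dimensional Gibbs states with hierarchical order. That correspondence requires exactly normalized transition weights, which an approximation such as Lemma 2 does not supply.
- Balasubramanian, Davydova, Lin and Thorngren [18] used a recursive cluster expansion to prove that a two-dimensional spin model has many metastable states that are stable under perturbations. Earlier, Poulin, Melko and Hastings [19] used locally hidden information to obtain robust memory in three dimensions.

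In our result the interaction is fixed to be (1), the lattice is planar and periodic, and the statements concern infinite-volume equilibrium states.

Self-simulation is due to Gács [17], and we use the form given in [7], where substitution rules and variable zoom factors are also treated. Renormalization of contour models goes back to Gawędzki, Kotecký and Kupiainen [20]. Lemmas 1 and 2 are related to Josephson circuits that generate higher harmonics [21] and to universal spin models [22]. The steps specific to this work are the planar realization in Lemma 2, the exact decoupling of small contours in Lemma 4, and their use to freeze the current at a positive density of bonds.

## V. Comments and conclusions

A periodic array of identical Josephson junctions in a uniform field can have an equilibrium chiral glass phase at any prescribed nonzero temperature. At high temperature the Gibbs state is unique [11], and time reversal makes every mean current zero. The array therefore undergoes a transition at a finite, nonzero temperature. This establishes the possibility raised in [1], with the currents as the frozen variables.

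The result has definite limits. The unit cell is far too large to fabricate. We do not estimate the width of the temperature interval or show that it extends to zero temperature. The frozen pattern is hierarchical, and we make no claim about replica symmetry breaking or critical exponents. The equilibrium ordering of the currents on the four lattices of [1] is not decided by our argument.
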